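\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.25cm,right=2.25cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\En}{\mathcal E}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bJ}{\mathbf J}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dV}{\,\mathrm d\|V\|}
\newcommand{\dH}{\,\mathrm d\Hd}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
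\allowdisplaybreaks

\begin{document}

\title[The Gibbs--Thomson law for the Cahn--Hilliard equation]{The Gibbs--Thomson law in the sharp interface limit\\ of weak solutions to the Cahn--Hilliard equation\\ with non-degenerate mobility and singular potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the Cahn--Hilliard equation with a continuous non-degenerate mobility and a logarithmic potential, in dimensions two and three. We prove that weak solutions with bounded initial energies converge, along a subsequence and globally in time, to a weak solution of the Mullins--Sekerka problem in which the Gibbs--Thomson law holds almost everywhere on the phase boundary. We assume neither convergence of the energies nor smoothness of the limit. Without such assumptions, the law was known only up to an unknown multiplicity factor. The main step is a stationary result in any dimension $d$: diffuse interfaces whose chemical potentials are bounded in $W^{1,p}$, $p>d/2$, satisfy the Gibbs--Thomson law in the limit. R\"oger and Tonegawa obtained this for $p>d$, a range which excludes the Cahn--Hilliard equation. We also deduce the corresponding limit for the Abels--Garcke--Gr\"un system.
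\end{abstract}

\maketitle

\section{Introduction}
The Cahn--Hilliard equation \cite{CH} describes how a binary mixture separates into two phases joined by a thin transition layer. Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded domain and let $\eps>0$ measure the thickness of the layer. The order parameter $\vphi$ and the chemical potential $\mu$ solve
\begin{align}
&\partial_t\vphi-\Div(m(\vphi)\nabla\mu)=0,&&\text{in }\Omega\times(0,\infty),\label{CH1}\\
&\mu=-\eps\Delta\vphi+\eps^{-1}f'(\vphi),&&\text{in }\Omega\times(0,\infty),\label{CH2}\\
&\partial_n\vphi=\partial_n\mu=0,&&\text{on }\partial\Omega\times(0,\infty),\label{CH3}
\end{align}
with $\vphi(0)=\vphi_0$. The mobility $m$ is positive, and the model case for $f$ is the Flory--Huggins potential
\begin{equation}\label{FH}
f(s)=\frac\theta2\big((1+s)\ln(1+s)+(1-s)\ln(1-s)\big)-\frac{\theta_0}2s^2+\mathrm{const},\qquad 0<\theta<\theta_0 .
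\end{equation}
It has two minimum points $\pm\beta\in(-1,1)$, and the constant is chosen so that $f(\pm\beta)=0$.

Global weak solutions exist \cite{BB}, but little is known about their regularity when $d=3$ and $m$ is merely continuous. Grasselli and Poiatti \cite{GP} showed that the energy inequality is nonetheless enough to settle the limit $t\to\infty$: every weak solution converges to one equilibrium. Here we work with the same solutions and address the other basic asymptotic question about the model, namely the limit $\eps\to0$.

Formal expansions \cite{Pego} predict that $\vphi$ tends to $\beta$ in a set $E(t)$ and to $-\beta$ outside, and that $\Gamma(t)=\Omega\cap\partial E(t)$ evolves by the Mullins--Sekerka flow
\begin{align}
&\Delta\mu=0,&&\text{in }\Omega\setminus\Gamma(t),\label{MS1}\\
&2\beta\,\mathcal V=m(-\beta)\,\partial_\nu\mu^{\rm out}-m(\beta)\,\partial_\nu\mu^{\rm in},&&\text{on }\Gamma(t),\label{MS2}\\
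&2\beta\mu=\sigma\kappa,&&\text{on }\Gamma(t).\label{GT}
\end{align}
Here $\nu$ is the outer normal to $E(t)$, $\mathcal V$ is the normal velocity, $\kappa=\Div_\Gamma\nu$, and $\sigma=\int_{-\beta}^\beta\sqrt{2f}$ is the surface tension. Equations \eqref{MS1}--\eqref{MS2} express the conservation of mass and are easy to recover. The difficulty lies in the Gibbs--Thomson law \eqref{GT}.

For constant mobility and a regular potential, Alikakos, Bates and Chen \cite{ABC} justified the limit for specially constructed initial data, as long as the flow stays smooth. Stoth \cite{Stoth} treated radial solutions. In general, however, droplets vanish, merge and split, so a global result must allow for singularities. One route is to \emph{assume} that the energies converge to $\sigma$ times the area of $\Gamma(t)$. Then \eqref{GT} holds in a distributional form \cite{LM}; see also \cite{KL}. That form is not stable when area is lost in the limit \cite{Sch97}, and area can be lost because several layers may collapse onto the same surface.

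Chen \cite{Chen} removed the assumption by passing to varifolds. The price is that \eqref{GT} is replaced by
\begin{equation}\label{GTN}
2\beta\mu=N\sigma\kappa ,
\end{equation}
where $N\geq1$ is an unknown multiplicity. Tonegawa \cite{Ton}, extending \cite{HT}, proved that $N$ is an odd integer for stationary sequences whose chemical potentials are bounded in $W^{1,p}$, $p>d/2$. Since $N$ is not determined by $E(t)$ and $\mu$ through any further equation, \eqref{GTN} does not identify the law of motion.

The work closest to ours is that of R\"oger and Tonegawa \cite{RT}. They proved that $N=1$ wherever $\mu\ne0$, provided that $p>d$. The Cahn--Hilliard equation only controls $\mu$ in $H^1(\Omega)$, so their theorem applies neither for $d=3$ nor for $d=2$. The same gap appears in the gradient flow approach of Le \cite{Le}, who formulated the missing lower bound as an $H^1$ version of a conjecture of De Giorgi and proved it for constant multiplicity. For sequences of \emph{sharp} interfaces, the whole range $p>d/2$ was covered by Sch\"atzle \cite{Sch01}. R\"oger \cite{Roger} used this to construct global weak solutions of the Mullins--Sekerka problem by time discretization. More recent developments include the solution concept of \cite{HS} and the weak-strong uniqueness principle of \cite{FHLS}. To our knowledge, it has remained open whether the Cahn--Hilliard equation itself produces \eqref{GT} for general data.

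We show that it does. Theorem \ref{thmGT} establishes the Gibbs--Thomson law for all $p>d/2$. Theorem \ref{thmCH} deduces that weak solutions of \eqref{CH1}--\eqref{CH3} with bounded initial energies converge, globally in time, to a weak solution of \eqref{MS1}--\eqref{GT} in R\"oger's sense.

As in \cite{GP}, we also consider the Abels--Garcke--Gr\"un (AGG) system \cite{AGG} for two fluids with different densities:
\begin{align}
&\partial_t(\rho(\vphi)\bv)+\Div\big(\bv\otimes(\rho(\vphi)\bv+\bJ)\big)-\Div(\eta(\vphi)D\bv)+\nabla\pi=\mu\nabla\vphi,\qquad\Div\bv=0,\label{AGG1}\\
&\partial_t\vphi+\bv\cdot\nabla\vphi-\Div(m(\vphi)\nabla\mu)=0,\qquad \bJ=-\tfrac{\rho_1-\rho_2}2m(\vphi)\nabla\mu .\label{AGG2}
\end{align}
It is supplemented by \eqref{CH2}--\eqref{CH3}, by $\bv=\mathbf 0$ on $\partial\Omega$, and by initial conditions. Its limit was identified in the varifold sense by Abels and Lengeler \cite{AL}, and weak solutions of the sharp interface model were constructed by other approximations in \cite{AR,AP}. In Theorem \ref{thmAGG} we recover the Gibbs--Thomson law for this system as well.

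We now explain the idea of the proof. Suppose that three layers converge to the same surface, with the phase $\beta$ below. Neighboring layers attract each other. The lowest one is pulled upwards and should satisfy $\sigma\kappa\geq2\beta\mu$, while the highest one should satisfy the opposite inequality. In \cite{RT} this picture is made rigorous with explicit barriers, at points where the limit surface is twice differentiable. Barriers require pointwise control of the chemical potentials, and this is the origin of the condition $p>d$.

We localize at the same kind of points, but we construct no barrier. Instead we minimize the energy, with the given forcing term, among the functions lying \emph{below the given solution} and above a smooth obstacle. The upper constraint exerts no force, because it is itself a solution. Hence the minimizer is a supersolution with exactly the same rough right-hand side. On the other hand, minimality removes all layers but one. For a single nearly flat layer, the inequality $\sigma\kappa\geq2\beta\mu$ follows from an integral identity, in which $\mu$ enters only through averages. This last step is a diffuse form of De Giorgi's harmonic approximation, and the excess that we use comes from \cite{Wang,FLS}.

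To pass to the evolution problem we split times into ``good'' and ``bad'' ones according to the size of the dissipation, as in \cite{FHLS,GP}. We use separation from $\pm1$ only at good times, an idea taken from \cite{GP}. In particular we do not need instantaneous strict separation, which is open for $d=3$.

\medskip
The paper is organized as follows. Section \ref{pre} fixes the notation, the assumptions and the notions of weak solution. The results are stated in Section \ref{main}. Sections \ref{secpoints} and \ref{secside} contain the proofs of the two lemmas behind the Gibbs--Thomson law. The Cahn--Hilliard equation is treated in Section \ref{secCH} and the AGG system in Section \ref{secAGG}. The results on varifolds that we quote are collected in the Appendix.

\section{Preliminaries}\label{pre}
\subsection{Notation and functional setting}
\begin{enumerate}[label=\textnormal{(N\arabic*)},leftmargin=*]
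\item \textbf{Function spaces.} We write $(\cdot,\cdot)$ for the inner product of $L^2(\Omega)$ and $\overline v$ for the mean of $v$ over $\Omega$. The closures of the solenoidal fields of $C_c^\infty(\Omega;\R^d)$ in $L^2$ and in $H^1$ are denoted by $\mathbf L^2_{\rm div}$ and $\mathbf H^1_{0,\rm div}$. A function in $W^{1,1}_\loc$ is identified with its Lebesgue value, which exists $\Hd$-a.e.

\item \textbf{Sets.} We write $x=(x',x_d)\in\R^{d-1}\times\R$ and $\nabla'$ for the gradient in $x'$. The balls of radius $r$ centered at the origin in $\R^d$ and $\R^{d-1}$ are $B_r$ and $D_r$, and $C_r=D_r\times(-r,r)$. If $E$ has finite perimeter $P(E)$ in the open set under consideration, then $\partial^*E$ is the part of its reduced boundary in that set, $\nu_E$ is the outer normal, and $\chi_E$ is the characteristic function.

\item\label{Ncurv} \textbf{Curvature.} We call $\partial^*E$ \emph{$C^2$-rectifiable} if countably many $C^2$ hypersurfaces $M_i$ cover it up to an $\Hd$-null set. In this case we set
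\[
\kappa_E=-\bH_{M_i}\cdot\nu_E\quad\text{on }\partial^*E\cap M_i,
\]
where $\bH_{M_i}$ is the mean curvature vector. Balls have positive curvature. Two $C^2$ hypersurfaces have the same mean curvature vector $\Hd$-a.e.\ on their intersection. Thus $\kappa_E$ is defined $\Hd$-a.e.\ and \emph{depends only on $E$}.

\item \textbf{Varifolds.} All varifolds are $(d-1)$-dimensional; see \cite{Simon}. An integral varifold $V$ has weight $\|V\|$ and integer multiplicity $N$. Its tangential gradient and divergence are $\nabla^V$ and $\Div_V$. It has mean curvature $\bH\in L^1_\loc(\|V\|)$ if
\begin{equation}\label{firstvar}
\int\Div_V\xi\dV=-\int\bH\cdot\xi\dV\qquad\text{for all fields }\xi\in C^1_c .
\end{equation}
\end{enumerate}

\subsection{Main assumptions}
For the evolution problems, $\Omega\subset\R^d$ is a bounded domain of class $C^2$, $d\in\{2,3\}$, and $0<\eps\leq1$. We assume the following.
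\begin{enumerate}[label=\textnormal{(A\arabic*)},leftmargin=*]
\item\label{Am} The mobility $m\in C([-1,1])$ is strictly positive.
\item\label{Af} The potential $f\in C([-1,1])\cap C^3(-1,1)$ satisfies $f'(s)\to\pm\infty$ as $s\to\pm1$. There are $0<\alpha<\beta<1$ and $c_0>0$ such that $f(\pm\beta)=0$, $f>0$ elsewhere, $f$ has exactly one critical point in $(-\beta,\beta)$, and $f''(s)\geq c_0$ for $\alpha\leq|s|<1$.
\end{enumerate}
The potential \eqref{FH} satisfies \ref{Af}. The stationary result is formulated for a regular potential:
\begin{enumerate}[label=\textnormal{(A\arabic*)},leftmargin=*,start=3]
\item\label{AW} $W\in C^3(\R)$, and there are $0<\alpha<\beta$ and $c_0>0$ such that $W(\pm\beta)=0$, $W>0$ elsewhere, $W$ has exactly one critical point in $(-\beta,\beta)$, and $W''(s)\geq c_0$ for $|s|\geq\alpha$.
\end{enumerate}
For the AGG system we add:
\begin{enumerate}[label=\textnormal{(H)},leftmargin=*]
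\item\label{AH} The viscosity $\eta$ is Lipschitz continuous and strictly positive on $[-1,1]$, and $\rho(s)=\frac{1+s}2\rho_1+\frac{1-s}2\rho_2$ with $\rho_1,\rho_2>0$.
\end{enumerate}

\subsection{Existence of a global weak solution}
Set
\[
\En_\eps(\vphi)=\int_\Omega\Big(\frac\eps2|\nabla\vphi|^2+\frac1\eps f(\vphi)\Big)\dx .
\]
Let $\vphi_0\in H^1(\Omega)$ satisfy $|\vphi_0|\leq1$ and $|\overline{\vphi_0}|<1$. We consider pairs $(\vphi,\mu)$ such that
\begin{equation}\label{class}
\begin{aligned}
&\vphi\in C_{\rm w}([0,\infty);H^1(\Omega))\cap L^2_\loc([0,\infty);H^2(\Omega)),\qquad\partial_t\vphi\in L^2(0,\infty;H^1(\Omega)'),\\
&\mu\in L^2_\loc([0,\infty);H^1(\Omega)),\qquad|\vphi|<1\text{ and \eqref{CH2} hold a.e.},\qquad\partial_n\vphi=0\text{ on }\partial\Omega .
\end{aligned}
\end{equation}
Such a pair is a \emph{weak solution} of \eqref{CH1}--\eqref{CH3} if $\vphi(0)=\vphi_0$ and
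\begin{align}
&\langle\partial_t\vphi,v\rangle+(m(\vphi)\nabla\mu,\nabla v)=0\qquad\text{for all }v\in H^1(\Omega)\text{ and a.e. }t,\label{weakCH}\\
&\En_\eps(\vphi(t))+\int_0^t\!\!\int_\Omega m(\vphi)|\nabla\mu|^2\dx\,\mathrm d\tau\leq\En_\eps(\vphi_0)\qquad\text{for all }t\geq0 .\label{enCH}
\end{align}

Let also $\bv_0\in\mathbf L^2_{\rm div}$. A \emph{weak solution} of the AGG system consists of a pair as in \eqref{class}, with $\vphi(0)=\vphi_0$, and a field $\bv\in C_{\rm w}([0,\infty);\mathbf L^2_{\rm div})\cap L^2(0,\infty;\mathbf H^1_{0,\rm div})$ with the following three properties. First,
\begin{equation}\label{weakAGG1}
\langle\partial_t\vphi,v\rangle-(\vphi\bv,\nabla v)+(m(\vphi)\nabla\mu,\nabla v)=0\qquad\text{for all }v\in H^1(\Omega)\text{ and a.e. }t .
\end{equation}
Second, for all solenoidal $\bw\in C_c^\infty(\Omega\times[0,\infty);\R^d)$,
\begin{equation}\label{weakAGG2}
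\begin{aligned}
&\int_0^\infty\Big(-(\rho(\vphi)\bv,\partial_t\bw)-\big(\bv,((\rho(\vphi)\bv+\bJ)\cdot\nabla)\bw\big)+(\eta(\vphi)D\bv,D\bw)\Big)\dt\\
&\qquad=(\rho(\vphi_0)\bv_0,\bw(0))-\int_0^\infty(\vphi\nabla\mu,\bw)\dt .
\end{aligned}
\end{equation}
Third, for all $t\geq0$,
\begin{equation}\label{enAGG}
\begin{aligned}
&\int_\Omega\frac{\rho(\vphi(t))}2|\bv(t)|^2\dx+\En_\eps(\vphi(t))+\int_0^t\!\!\int_\Omega\big(\eta(\vphi)|D\bv|^2+m(\vphi)|\nabla\mu|^2\big)\dx\,\mathrm d\tau\\
&\qquad\leq\int_\Omega\frac{\rho(\vphi_0)}2|\bv_0|^2\dx+\En_\eps(\vphi_0).
\end{aligned}
\end{equation}
Weak solutions of the two problems exist by \cite{BB} and \cite{ADG}; see \cite[Section 2.3]{GP}. Their uniqueness is not needed. In both cases $\overline{\vphi(t)}=\overline{\vphi_0}$ for all $t$.

\section{Main results}\label{main}
\subsection{The Gibbs--Thomson law}\label{mainGT}
In this subsection $d\geq2$ is arbitrary, $U\subset\R^d$ is a bounded Lipschitz domain, and $W$ satisfies \ref{AW}. Given $\eps_j\to0$, we put
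\[
e_j(w)=\frac{\eps_j}2|\nabla w|^2+\frac1{\eps_j}W(w),\qquad\Phi(s)=\int_{-\beta}^s\sqrt{2W},\qquad\sigma=\Phi(\beta).
\]
Let $p>d/2$, and let $u_j\in H^1(U)\cap L^\infty(U)$ and $\mu_j\in W^{1,p}(U)$ satisfy
\begin{gather}
-\eps_j\Delta u_j+\eps_j^{-1}W'(u_j)=\mu_j\quad\text{in }U,\label{ell}\\
\sup_j\Big(\|u_j\|_{L^\infty(U)}+\int_Ue_j(u_j)\dx+\|\mu_j\|_{W^{1,p}(U)}\Big)<\infty,\label{ellbd}\\
u_j\to\beta(2\chi_E-1)\ \text{ in }L^1(U),\qquad\mu_j\rightharpoonup\mu\ \text{ in }W^{1,p}(U).\label{ellconv}
\end{gather}
The convergences \eqref{ellconv} always hold along a subsequence, with $E$ of finite perimeter \cite{Modica}. Lowering $p$, we may suppose that $p<d$. Note that $\mu_j\to\mu$ in $L^2(U)$ and that $u_j\in H^2_\loc(U)$. By Theorem \ref{thmTon}, along a further subsequence, $e_j(u_j)\dx\rightharpoonup\sigma\|V\|$ for an integral varifold $V$. We fix such a subsequence.

The first lemma, proved in Section \ref{secpoints}, describes a typical point of the phase boundary.

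\begin{lemma}\label{points}
Assume \eqref{ell}--\eqref{ellconv}. Then $\partial^*E$ is $C^2$-rectifiable, and $\Hd$-a.e.\ point of $\partial^*E$ has the following property. Choose Euclidean coordinates in which the point is the origin and $\nu_E(0)$ is the last basis vector. Then there is a quadratic form $Q$ on $\R^{d-1}$ such that $-\Delta Q=\kappa_E(0)$ and, as $r\to0$,
\begin{gather}
\sup\big\{|x_d-Q(x')|:\ x\in\spt\|V\|\cap\overline{C_r}\big\}=o(r^2),\label{flat}\\
\int_{C_r}\Big(|\nabla\mu|+\frac1r|\mu-\mu(0)|\Big)\dx=o(r^{d-1}).\label{leb}
\end{gather}
\end{lemma}

The second lemma is the heart of the paper. It is proved in Section \ref{secside}.

\begin{lemma}\label{side}
Assume \eqref{ell}--\eqref{ellconv}. Suppose that $0\in\partial^*E$, that $\nu_E(0)$ is the last basis vector, and that \eqref{flat}--\eqref{leb} hold for a quadratic form $Q$. Then
\[
-\sigma\Delta Q\geq2\beta\mu(0).
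\]
\end{lemma}

\begin{theorem}\label{thmGT}
Let $d\geq2$ and $p>d/2$, and assume \ref{AW} and \eqref{ell}--\eqref{ellconv}. Then $\partial^*E$ is $C^2$-rectifiable and
\begin{equation}\label{GTae}
\sigma\kappa_E=2\beta\mu\qquad\Hd\text{-a.e. on }\partial^*E .
\end{equation}
Moreover, every limit varifold $V$ has multiplicity one at $\Hd$-a.e.\ point of $\partial^*E\cap\{\mu\neq0\}$.
\end{theorem}

\begin{proof}
At a point given by Lemma \ref{points}, Lemma \ref{side} yields $\sigma\kappa_E(0)\geq2\beta\mu(0)$. Now replace $u_j$, $\mu_j$ and $W(s)$ by $-u_j$, $-\mu_j$ and $W(-s)$, and reflect $x_d$. The hypotheses of Lemma \ref{side} are preserved, with $-Q$ in place of $Q$, and we obtain the opposite inequality. This proves \eqref{GTae}. By Theorems \ref{thmTon} and \ref{thmMenne}, we also have $N\sigma\kappa_E=2\beta\mu$ a.e.\ on $\partial^*E$. Hence $N=1$ a.e.\ where $\mu\neq0$.
\end{proof}

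\begin{remark}
The restriction to $\{\mu\ne0\}$ in the last assertion is necessary. Gluing three parallel one-dimensional transitions at mutual distance $\sqrt{\eps_j}$ gives a sequence with $\mu=0$ and $N=3$.
\end{remark}

\begin{remark}
For $d\leq3$ and $p=2$, Theorem \ref{thmGT} and lower semicontinuity give
\[
\liminf_{j\to\infty}\int_U|\nabla\mu_j|^2\dx\geq\inf\Big\{\int_U|\nabla v|^2\dx:\ v\in H^1(U),\ 2\beta v=\sigma\kappa_E\text{ on }\partial^*E\Big\}.
\]
This is the lower bound conjectured in \cite{Le}. No assumption on the multiplicity or on the smoothness of $E$ is required.
\end{remark}

\subsection{The Cahn--Hilliard equation with non-degenerate mobility}
We return to $d\in\{2,3\}$ and to the singular potential $f$, with $\sigma=\int_{-\beta}^\beta\sqrt{2f}$. Let $\eps_j\to0$. Our only hypothesis on the initial data is
\begin{equation}\label{data}
\En_{\eps_j}(\vphi_{0,j})\to\En_*<\infty,\qquad\overline{\vphi_{0,j}}\to k\in(-\beta,\beta).
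\end{equation}
The condition on $k$ says that both phases are present.

\begin{theorem}\label{thmCH}
Assume \ref{Am}, \ref{Af} and \eqref{data}, and let $(\vphi_j,\mu_j)$ be any weak solutions of \eqref{CH1}--\eqref{CH3} with $\eps=\eps_j$ and initial data $\vphi_{0,j}$. Then there are sets $E(t)\subset\Omega$ of finite perimeter, $t\geq0$, and a function $\mu\in L^2_\loc([0,\infty);H^1(\Omega))$ such that, with $\vphi(t)=\beta(2\chi_{E(t)}-1)$, the following hold along a subsequence.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item\label{i} For every $T>0$, $\vphi_j\to\vphi$ in $C([0,T];L^2(\Omega))$ and $\mu_j\rightharpoonup\mu$ in $L^2(0,T;H^1(\Omega))$. Moreover, $\partial_t\vphi\in L^2(0,\infty;H^1(\Omega)')$.
\item\label{ii} For a.e.\ $t>0$, the set $\partial^*E(t)$ is $C^2$-rectifiable, $\kappa_{E(t)}\in L^4_\loc(\partial^*E(t))$, and
\[
\sigma\kappa_{E(t)}=2\beta\mu(t)\qquad\Hd\text{-a.e. on }\partial^*E(t).
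\]
There is also an integral varifold $V_t$ in $\Omega$, with mean curvature $\bH\in L^4_\loc(\|V_t\|)$, such that $\|V_t\|\geq\Hd\llcorner\partial^*E(t)$ and $\bH=-\kappa_{E(t)}\nu_{E(t)}$ a.e.\ on $\partial^*E(t)$.
\item\label{iii} The pair $(\vphi,\mu)$ satisfies \eqref{weakCH}, which is the weak form of \eqref{MS1}--\eqref{MS2}, and
\[
\sigma P(E(t))+\int_0^t\!\!\int_\Omega m(\vphi)|\nabla\mu|^2\dx\,\mathrm d\tau\leq\En_*\qquad\text{for all }t\geq0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The last part of \ref{ii} says that $\kappa_{E(t)}$ is the generalized mean curvature used in \cite{Roger}. As in that notion of solution, the law is an interior statement. We make no claim about the contact angle at $\partial\Omega$ or about uniqueness of the limit, and we do not exclude that $V_t$ carries mass away from $\partial^*E(t)$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thmCH} does not use the singularity of $f$. It applies equally to the classical potential $f(s)=\frac14(s^2-\beta^2)^2$, with $m$ continuous on $\R$ and bounded between two positive constants, once the constraint $|\vphi|<1$ is dropped. To our knowledge the result is new also in that case, even for constant mobility.
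\end{remark}

\subsection{The Abels--Garcke--Gr\"un system with non-degenerate mobility}
\begin{theorem}\label{thmAGG}
Assume \ref{Am}, \ref{Af}, \ref{AH} and \eqref{data}, and let $\bv_{0,j}\to\bv_0$ in $\mathbf L^2_{\rm div}$. Let $(\bv_j,\vphi_j,\mu_j)$ be any corresponding weak solutions of the AGG system with $\eps=\eps_j$. Then, along a subsequence, assertions \ref{i} and \ref{ii} of Theorem \ref{thmCH} hold. Moreover, for every $T>0$, $\bv_j\to\bv$ strongly in $L^2(0,T;\mathbf L^2_{\rm div})$ and weakly in $L^2(0,T;\mathbf H^1_{0,\rm div})$.

The limit satisfies \eqref{weakAGG1} and \eqref{weakAGG2} with $\vphi_0=\vphi(0)$, and the force in \eqref{weakAGG2} is the surface tension of the phase boundary:
\begin{equation}\label{force}
(\vphi\nabla\mu,\bw)=\sigma\int_{\partial^*E(t)}\kappa_{E(t)}\,\bw\cdot\nu_{E(t)}\dH
\end{equation}
for a.e.\ $t$ and all solenoidal $\bw\in C_c^\infty(\Omega;\R^d)$. Finally, \eqref{enAGG} holds for a.e.\ $t$, with $\En_\eps(\vphi(t))$ replaced by $\sigma P(E(t))$ and $\En_\eps(\vphi_0)$ replaced by $\En_*$.
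\end{theorem}

\section{Proof of Lemma \ref{points}}\label{secpoints}
Put $n=d-1$. By Theorem \ref{thmTon}, $V$ has mean curvature $\bH\in L^q_\loc(\|V\|)$ for some $q>n$, and $\|V\|\geq\Hd\llcorner\partial^*E$. Theorem \ref{thmMenne} then shows that $\partial^*E$ is $C^2$-rectifiable. Estimates like \eqref{flat} go back to Sch\"atzle \cite{Sch04}. We give a short derivation from Theorem \ref{thmMenne}.

\textbf{Step 1. Choice of the point.}
Fix one of the $C^2$ hypersurfaces covering $\partial^*E$ and call it $M$. At $\Hd$-a.e.\ point $x_0\in\partial^*E\cap M$ the following hold:
\begin{itemize}[leftmargin=*]
\item $\nu_E(x_0)$ is normal to $M$, and $\kappa_E(x_0)=-\bH_M(x_0)\cdot\nu_E(x_0)$;
\item $x_0$ is a Lebesgue point of $\mu$, and $\int_{B_r(x_0)}|\nabla\mu|\dx=o(r^n)$;
\item $\int_{B_r(x_0)\setminus M}(1+|\bH|^q)\dV=o(r^n)$.
\end{itemize}
The two decay statements are instances of a standard density theorem \cite[\S3]{Simon}: a Radon measure which vanishes on a Borel set has zero $n$-dimensional density at $\mathcal H^n$-a.e.\ point of that set.

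Take such a point as the origin, with $\nu_E(0)$ as last basis vector. Then \eqref{leb} holds. Near $0$ we have $M=\{x_d=\gamma(x')\}$, where $\gamma\in C^2$, $\gamma(0)=0$ and $\nabla\gamma(0)=0$. Let $Q$ be the second order Taylor polynomial of $\gamma$ at $0$. Then $-\Delta Q=\kappa_E(0)$ and $\gamma-Q=o(|x'|^2)$. Set
\[
h(r)=\sup_{x\in\spt\|V\|\cap B_r}|x_d-\gamma(x')|,\qquad
\omega(r)=\Big(r^{-n}\int_{B_{2r}\setminus M}(1+|\bH|^q)\dV\Big)^{1/q}.
\]
We know that $\omega(r)\to0$, and it remains to prove that $h(r)=o(r^2)$.

\textbf{Step 2. A mean value inequality.}
Let $\Theta$ be a smooth, even, convex function with $0\leq\Theta(s)\leq|s|$ and $|\Theta'|\leq1$. Put $g(x)=\Theta(x_d-\gamma(x'))$. The constants below do not depend on $\Theta$. Both $g$ and $\nabla g$ vanish on $M$. By convexity, near the origin,
\[
\Div_V\nabla g+\bH\cdot\nabla g\geq-C(1+|\bH|)\chi_{\R^d\setminus M}.
\]
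Taking $\xi=\phi\nabla g$ in \eqref{firstvar}, we find, for smooth $\phi\geq0$ supported near the origin,
\begin{equation}\label{subh}
-\int\nabla^V\phi\cdot\nabla^Vg\dV\geq-C\int_{\R^d\setminus M}\phi\,(1+|\bH|)\dV .
\end{equation}

Let $\lambda$ be smooth and nonincreasing, with $\lambda=1$ on $[0,\frac12]$ and $\lambda=0$ on $[1,\infty)$. For small $r$, $y\in\spt\|V\|\cap B_r$ and $0<s\leq r$, define
\[
\lambda_s(x)=\lambda(|x-y|/s),\qquad I(s)=s^{-n}\int\lambda_s\,g\dV .
\]
We use \eqref{firstvar} with $\xi=\lambda_sg\,(x-y)$. Since $\lambda'\leq0$ and $|\nabla^V|x-y||\leq1$, we obtain
\[
s^{n+1}I'(s)\geq\int\lambda_s\,(x-y)\cdot(\nabla^Vg+g\bH)\dV .
\]
Now $\lambda_s(x-y)=-\nabla\phi_s$, where $\phi_s=s^2\int_{|x-y|/s}^\infty\tau\lambda(\tau)\,\mathrm d\tau$ takes values in $[0,s^2]$ and vanishes outside $B_s(y)$. Hence \eqref{subh}, H\"older's inequality and the upper bound in Lemma \ref{lemdens} give
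\[
I'(s)\geq-Cs^{-n}\big(s+h(2r)\big)\int_{B_s(y)\setminus M}(1+|\bH|)\dV\geq-C\big(s+h(2r)\big)\Big(\frac rs\Big)^{n/q}\omega(r).
\]
The right-hand side is integrable at $s=0$ because $q>n$. The lower bound in Lemma \ref{lemdens} gives $\liminf_{s\to0}I(s)\geq c\,g(y)$, while $I(r)\leq h(2r)\omega(r)^q$. We integrate over $(0,r)$, let $\Theta(s)\to|s|$, and take the supremum over $y$. For small $r$ this yields
\[
h(r)\leq C\omega(r)\big(h(2r)+r^2\big).
\]
Thus $a(r)=h(r)/r^2$ satisfies $a(r)\leq C\omega(r)(4a(2r)+1)$. As soon as $4C\omega(r)\leq\frac12$, iteration shows that $a$ is bounded near $0$. The same inequality then gives $a(r)\to0$, which proves \eqref{flat}. \qed

\section{Proof of Lemma \ref{side}}\label{secside}
Fix $\delta\in(0,1)$ and put $\varrho(x)=x_d-Q(x')$. We shall let $j\to\infty$ first, then $r\to0$, and finally $\delta\to0$. The constants $C$ are independent of $j$, $r$ and $\delta$. Terms written as $o(r^k)$ are independent of $j$.

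By \eqref{flat}, for small $r$ we have $\overline{C_r}\subset U$, $|Q|+4r^2<r/4$ on $D_r$, and
\[
\spt\|V\|\cap\overline{C_r}\subset\{|\varrho|<\delta r^2\}.
\]
The compact sets $G^+=\overline{C_r}\cap\{\varrho\leq-\delta r^2\}$ and $G^-=\overline{C_r}\cap\{\varrho\geq\delta r^2\}$ are connected and do not meet $\spt\|V\|$. By Theorem \ref{thmTon}, on each of them $u_j$ converges uniformly to $\beta$ or to $-\beta$. The signs are determined by $\nu_E(0)$ when $r$ is small. Therefore
\begin{equation}\label{outside}
u_j\to\pm\beta\ \text{ uniformly on }G^\pm,\qquad\int_{G^\pm}e_j(u_j)\dx\to0 .
\end{equation}
We also set
\[
S=C_r\cap\{|\varrho|\leq4\delta r^2\},\qquad\text{so that}\quad S\subset\{|x_d|<r/4\},\quad|S|\leq C\delta r^{d+1}.
\]

\textbf{Step 1. An obstacle problem below $u_j$.}
Let $K=\beta+\sup_j\|u_j\|_{L^\infty(U)}$. Choose a smooth nonincreasing function $\vartheta$ with $\vartheta=0$ on $(-\infty,-4\delta r^2]$ and $\vartheta=-K$ on $[-3\delta r^2,\infty)$. Set $\psi=\vartheta(\varrho)$. Then $\partial_d\psi\leq0$, and by \eqref{outside} we have $\psi\leq u_j$ in $C_r$ for large $j$. By the direct method, the functional
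\[
\mathcal F_j(w)=\int_{C_r}\big(e_j(w)-\mu_jw\big)\dx
\]
has a minimizer $w_j$ in the convex set
\[
\mathcal A_j=\{w\in H^1(C_r):\ \psi\leq w\leq u_j\}.
\]
No boundary condition is imposed. Note that $|w_j|\leq K$. The minimizer solves a double obstacle problem for the Laplacian, with right-hand side in $L^2$ and obstacles in $H^2$. By the Lewy--Stampacchia inequalities, $w_j\in H^2_\loc(C_r)$; see \cite[Chapter 4]{Troi}. Define
\[
\Lambda_j=-\eps_j\Delta w_j+\eps_j^{-1}W'(w_j)-\mu_j .
\]
For $\phi\in C_c^\infty(C_r;[0,1])$, the functions $w_j+\phi(u_j-w_j)$ and $w_j+\phi(\psi-w_j)$ belong to $\mathcal A_j$. Using them in the variational inequality, we get
\[
\Lambda_j(u_j-w_j)\geq0,\qquad\Lambda_j(w_j-\psi)\leq0\qquad\text{a.e. in }C_r .
\]
So $\Lambda_j\geq0$ a.e.\ on $\{w_j<u_j\}$. On $\{w_j=u_j\}$ we have $\Delta w_j=\Delta u_j$ a.e., and there $\Lambda_j=0$ by \eqref{ell}. Hence $\Lambda_j\geq0$ a.e.\ in $C_r$, and consequently $\Lambda_j=0$ a.e.\ on $\{w_j>\psi\}$. Since $\nabla w_j=\nabla\psi$ a.e.\ on $\{w_j=\psi\}$, we conclude that
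\begin{equation}\label{sign}
\Lambda_j\,\partial_dw_j=\Lambda_j\,\partial_d\psi\leq0\qquad\text{a.e. in }C_r .
\end{equation}

\textbf{Step 2. A competitor with a single layer.}
By truncating the optimal one-dimensional profile, we find Lipschitz functions $\mathsf q_j:\R\to[-\beta,\beta]$ with
\[
\mathsf q_j(s)=\pm\beta\ \text{ for }\pm s\geq\eps_j^{-1/2},\qquad\int_\R\Big(\frac12|\mathsf q_j'|^2+W(\mathsf q_j)\Big)\,\mathrm ds\to\sigma .
\]
Put $q_j=\mathsf q_j\big(-(\varrho+2\delta r^2)/\eps_j\big)$. For large $j$ we have $q_j=\beta$ where $\varrho\leq-3\delta r^2$ and $q_j=-\beta$ where $\varrho\geq-\delta r^2$. In particular $q_j\geq\psi$, so that $v_j=\min\{q_j,u_j\}$ belongs to $\mathcal A_j$. Since $|\nabla\varrho|^2=1+|\nabla Q|^2$,
\begin{equation}\label{enq}
\limsup_{j\to\infty}\int_{C_r}e_j(q_j)\dx\leq\sigma\int_{D_r}(1+|\nabla Q|^2)\,\mathrm dx'\leq\sigma|D_r|+Cr^{d+1}.
\end{equation}

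We claim that $u_j$ has vanishing energy on $C_r\cap\{u_j<q_j\}$. This set is contained in $G^+\cup\{u_j<-\beta\}$, and $G^+$ is covered by \eqref{outside}. Let $z_j=\min\{u_j+\beta,0\}$. By \ref{AW},
\[
W'(s)(s+\beta)\geq W(s)\geq\frac{c_0}2(s+\beta)^2\qquad\text{for }s\leq-\beta .
\]
Together with \eqref{ellbd}, this gives $\|z_j\|_{L^2(U)}=O(\eps_j^{1/2})$ and $\|\nabla z_j\|_{L^2(U)}=O(\eps_j^{-1/2})$. Take $\phi\in C_c^\infty(U)$ with $\phi=1$ on $C_r$ and test \eqref{ell} with $\phi^2z_j$. We obtain
\[
\int_{\{u_j<-\beta\}}\phi^2e_j(u_j)\dx\leq\int_U\phi^2\mu_jz_j\dx-2\eps_j\int_U\phi z_j\nabla\phi\cdot\nabla z_j\dx\to0 .
\]
This proves the claim. Hence \eqref{enq} also holds with $v_j$ in place of $q_j$.

Minimality now gives
\begin{equation}\label{minim}
\int_{C_r}e_j(w_j)\dx\leq\int_{C_r}e_j(v_j)\dx+\int_{C_r}\mu_j(w_j-v_j)\dx .
\end{equation}
In particular the energies of $w_j$ are bounded. By \cite{Modica}, along a subsequence, $w_j$ converges in $L^s(C_r)$ for all $s<\infty$ to a function $w_*$ with values in $\{\pm\beta\}$. Below $S$ we have $w_j\geq\psi=0$, and above $S$ we have $w_j\leq u_j\to-\beta$. Therefore
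\begin{equation}\label{wstar}
w_*=\beta\ \text{ in }C_r\cap\{\varrho<-4\delta r^2\},\qquad w_*=-\beta\ \text{ in }C_r\cap\{\varrho>4\delta r^2\}.
\end{equation}
The functions $v_j$ have the same limits in these two sets. Thus, by \eqref{leb},
\[
\limsup_{j\to\infty}\int_{C_r}\mu_j(w_j-v_j)\dx\leq2K\int_S|\mu|\dx\leq2K\Big(|\mu(0)||S|+\int_{C_r}|\mu-\mu(0)|\dx\Big)=o(r^d).
\]
Inserting this and \eqref{enq} into \eqref{minim}, we arrive at
\begin{equation}\label{enw}
\limsup_{j\to\infty}\int_{C_r}e_j(w_j)\dx\leq\sigma|D_r|+o(r^d).
\end{equation}

\textbf{Step 3. The excess of $w_j$.}
Set
\[
a_j=\sqrt{\eps_j}\,\nabla'w_j,\qquad b_j=\sqrt{\eps_j}\,\partial_dw_j+\sqrt{2W(w_j)/\eps_j}.
\]
Direct computations give
\begin{equation}\label{alg}
e_j(w_j)=\tfrac12\big(|a_j|^2+b_j^2\big)-\partial_d\Phi(w_j),\qquad\eps_j\,\partial_dw_j\,\nabla'w_j=b_ja_j-\nabla'\Phi(w_j).
\end{equation}
Let $\lambda_1=\lambda_1(x_d)\in[0,1]$ be smooth, equal to $1$ on $[-r/4,r/4]$, and supported in $(-r/2,r/2)$. The first identity in \eqref{alg} yields
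\[
\int_{C_r}(1-\lambda_1)e_j(w_j)\dx+\frac12\int_{C_r}\lambda_1\big(|a_j|^2+b_j^2\big)\dx=\int_{C_r}e_j(w_j)\dx-\int_{C_r}\lambda_1'\,\Phi(w_j)\dx .
\]
By \eqref{wstar}, the last integral converges to $\sigma|D_r|$. Since $|a_j|^2+b_j^2\leq4e_j(w_j)$ pointwise, \eqref{enw} implies
\begin{equation}\label{excess}
\limsup_{j\to\infty}\Big(\int_{C_r}\big(|a_j|^2+b_j^2\big)\dx+\int_{C_r\cap\{|x_d|\geq r/2\}}e_j(w_j)\dx\Big)=o(r^d).
\end{equation}

\textbf{Step 4. A vertical variation.}
Fix $\zeta_0\in C_c^\infty(D_1)$ with $\zeta_0\geq0$ and $\int\zeta_0=1$, and put $\zeta(x')=r^2\zeta_0(x'/r)$. Then
\[
\int_{D_r}\zeta\,\mathrm dx'=r^{d+1},\qquad|\zeta|+r|\nabla\zeta|+r^2|\Delta\zeta|\leq Cr^2 .
\]
Let $\lambda_2=\lambda_2(x_d)\in[0,1]$ be smooth, equal to $1$ on $[-r/2,r/2]$, supported in $(-r,r)$, and such that $|\lambda_2'|\leq C/r$. Since $w_j\in H^2_\loc(C_r)$ is bounded,
\[
(\Lambda_j+\mu_j)\,\partial_dw_j=\partial_de_j(w_j)-\Div(\eps_j\,\partial_dw_j\nabla w_j).
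\]
We multiply by $\zeta\lambda_2\geq0$, integrate by parts, and use \eqref{sign}:
\[
\int_{C_r}\Big(\lambda_2\,\eps_j\,\partial_dw_j\,\nabla'w_j\cdot\nabla\zeta+\zeta\lambda_2'\big(\eps_j|\partial_dw_j|^2-e_j(w_j)\big)+w_j\,\zeta\,\partial_d(\lambda_2\mu_j)\Big)\dx\leq0 .
\]
Inserting the second identity in \eqref{alg} and integrating by parts in $x'$, we get
\begin{align*}
-\int_{C_r}\lambda_2\,\Phi(w_j)\,\Delta\zeta\dx\geq{}&\int_{C_r}w_j\,\zeta\,\partial_d(\lambda_2\mu_j)\dx\\
&-Cr\int_{C_r}|a_j||b_j|\dx-Cr\int_{C_r\cap\{|x_d|\geq r/2\}}e_j(w_j)\dx .
\end{align*}
We let $j\to\infty$. We use \eqref{excess}, the strong convergence of $w_j$, and the weak convergence of $\mu_j$ in $W^{1,p}$. The result is
\begin{equation}\label{key}
-\int_{C_r}\lambda_2\,\Phi(w_*)\,\Delta\zeta\dx\geq\int_{C_r}w_*\,\zeta\,\partial_d(\lambda_2\mu)\dx-o(r^{d+1}).
\end{equation}

It remains to evaluate the two integrals. By \eqref{wstar}, $\Phi(w_*)=\sigma\chi_{\{\varrho<0\}}$ outside $S$, and $0\leq\Phi(w_*)\leq\sigma$ everywhere. Moreover,
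\[
\int_{-r}^r\lambda_2\,\chi_{\{\varrho<0\}}\,\mathrm dx_d=Q(x')+\int_{-r}^0\lambda_2\,\mathrm dx_d ,
\]
and the last term does not depend on $x'$. Hence
\[
-\int_{C_r}\lambda_2\,\Phi(w_*)\,\Delta\zeta\dx\leq-\sigma\int_{D_r}Q\,\Delta\zeta\,\mathrm dx'+C|S|\leq(-\sigma\Delta Q+C\delta)\,r^{d+1}.
\]
On the right-hand side of \eqref{key} we write $\mu=\mu(0)+(\mu-\mu(0))$. By \eqref{wstar}, $\int_{-r}^rw_*\lambda_2'\,\mathrm dx_d=2\beta$, so the constant part contributes $2\beta\mu(0)r^{d+1}$. By \eqref{leb}, the remainder is bounded by
\[
Cr^2\int_{C_r}\Big(|\nabla\mu|+\frac1r|\mu-\mu(0)|\Big)\dx=o(r^{d+1}).
\]
Dividing \eqref{key} by $r^{d+1}$ and letting $r\to0$, we find $-\sigma\Delta Q+C\delta\geq2\beta\mu(0)$. Since $\delta$ is arbitrary, the lemma is proved. \qed

\section{Proof of Theorem \ref{thmCH}}\label{secCH}
We begin with a separation estimate at a fixed time, which is uniform in $\eps$.

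\begin{lemma}\label{sep}
Assume \ref{Af}. Let $\vphi\in H^2(\Omega)$ and $\mu\in H^1(\Omega)$ satisfy \eqref{CH2} a.e., with $\partial_n\vphi=0$ on $\partial\Omega$. Then
\[
\|\vphi\|_{L^\infty(\Omega)}\leq\beta+C\eps^{1/2}\|\mu\|_{H^1(\Omega)},
\]
where $C$ depends only on $\Omega$ and $c_0$.
\end{lemma}

\begin{proof}
Let $\Delta_N$ be the Neumann Laplacian and set $y=(c_0-\eps^2\Delta_N)^{-1}(\eps|\mu|)\geq0$. Then
\[
-\eps^2\Delta(\vphi-\beta-y)+f'(\vphi)-c_0y\leq0 .
\]
We test with $(\vphi-\beta-y)^+$. Since $f'(s)\geq c_0(s-\beta)$ for $s\geq\beta$, we obtain $\vphi\leq\beta+y$. In the same way, $\vphi\geq-\beta-y$. The standard bound $\|e^{\tau\Delta_N}\|_{L^6\to L^\infty}\leq C(1+\tau^{-d/12})$ gives
\[
\|y\|_{L^\infty(\Omega)}\leq C\eps\int_0^\infty e^{-c_0s}\big(1+(\eps^2s)^{-d/12}\big)\,\mathrm ds\ \|\mu\|_{L^6(\Omega)}\leq C\eps^{1-d/6}\|\mu\|_{H^1(\Omega)}.
\]
As $d\leq3$ and $\eps\leq1$, the assertion follows.
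\end{proof}

The next statement does not involve the evolution equation, so it serves for both models.

\begin{proposition}\label{transfer}
Assume \ref{Af}. Let $\eps_j\to0$ and let $(\vphi_j,\mu_j)$ satisfy \eqref{class} with $\eps=\eps_j$. Suppose that $\overline{\vphi_j(t)}=k_j\to k\in(-\beta,\beta)$ and that, for some $L>0$,
\begin{equation}\label{bounds}
\sup_{t\geq0}\En_{\eps_j}(\vphi_j(t))+\|\nabla\mu_j\|_{L^2(\Omega\times(0,\infty))}+\|\partial_t\vphi_j\|_{L^2(0,\infty;H^1(\Omega)')}\leq L .
\end{equation}
Then assertions \ref{i} and \ref{ii} of Theorem \ref{thmCH} hold along a subsequence.
\end{proposition}

\begin{proof}
\textbf{Step 1. Compactness of $\vphi_j$.}
The set
\[
\mathcal K=\big\{g=\beta(2\chi_E-1):\ \sigma P(E)\leq L,\ \overline g=k\big\}
\]
is compact in $L^2(\Omega)$. By the compactness and lower semicontinuity theorem of \cite{Modica},
\begin{equation}\label{nearK}
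\sup_{t\geq0}\dist_{L^2(\Omega)}(\vphi_j(t),\mathcal K)\to0 .
\end{equation}
By \eqref{bounds} and the Arzel\`a--Ascoli theorem, a subsequence converges in $H^1(\Omega)'$, locally uniformly in time, to a function $\vphi$ with values in $\mathcal K$. The $L^2(\Omega)$ and $H^1(\Omega)'$ topologies coincide on $\mathcal K$. By \eqref{nearK}, the convergence therefore takes place in $C([0,T];L^2(\Omega))$ for every $T$. We write $\vphi(t)=\beta(2\chi_{E(t)}-1)$. The assertion on $\partial_t\vphi$ follows from \eqref{bounds}.

\textbf{Step 2. A bound for $\mu_j$.}
We adapt an argument of Chen \cite{Chen}. For a.e.\ $t$ we have $\vphi_j(t)\in H^2(\Omega)$ and $f'(\vphi_j(t))\in L^2(\Omega)$. Let $\xi\in C_c^\infty(\Omega;\R^d)$. Multiplying \eqref{CH2} by $\xi\cdot\nabla\vphi_j$, we get
\[
\int_\Omega\vphi_j\Div(\mu_j\xi)\dx=\int_\Omega\Big(\Big(\frac{\eps_j}2|\nabla\vphi_j|^2+\frac{f(\vphi_j)}{\eps_j}\Big)\Div\xi-\eps_j\nabla\vphi_j\cdot\nabla\xi\,\nabla\vphi_j\Big)\dx .
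\]
The right-hand side is bounded by $CL\|\nabla\xi\|_{L^\infty(\Omega)}$. No element of $\mathcal K$ is constant, because $|k|<\beta$. So for each $g\in\mathcal K$ there is a field $\xi$ with $(g,\Div\xi)=2$. By compactness and \eqref{nearK}, there is a finite family of fields such that, for large $j$ and every $t$, one of them satisfies $(\vphi_j(t),\Div\xi)\geq1$. We use this field above, split $\mu_j=\overline{\mu_j}+(\mu_j-\overline{\mu_j})$, and apply Poincar\'e's inequality. This gives
\[
\|\mu_j(t)\|_{H^1(\Omega)}\leq C\big(1+\|\nabla\mu_j(t)\|_{L^2(\Omega)}\big)\qquad\text{for a.e. }t .
\]
Hence, along a subsequence which we now fix, $\mu_j\rightharpoonup\mu$ in $L^2(0,T;H^1(\Omega))$ for every $T$. This proves \ref{i}.

\textbf{Step 3. Good times.}
By Fatou's lemma,
\[
R(t):=\liminf_{j\to\infty}\|\mu_j(t)\|_{H^1(\Omega)}<\infty\qquad\text{for a.e. }t .
\]
Fix such a time, at which the hypotheses of Lemma \ref{sep} also hold for every $j$. Consider \emph{any} subsequence along which $\mu_j(t)$ converges weakly in $H^1(\Omega)$, and call the limit $\widetilde\mu$. Choose $b\in(\beta,1)$ and a potential $W$ satisfying \ref{AW} with $W=f$ on $[-b,b]$. By Lemma \ref{sep}, $|\vphi_j(t)|\leq b$ for all large $j$ in the subsequence. Thus $u_j=\vphi_j(t)$ satisfies \eqref{ell}--\eqref{ellconv} with $U=\Omega$, $p=2>d/2$ and $E=E(t)$.

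By Theorem \ref{thmGT}, $\partial^*E(t)$ is $C^2$-rectifiable and $2\beta\widetilde\mu=\sigma\kappa_{E(t)}$ on it. Theorems \ref{thmTon} and \ref{thmMenne} provide the varifold $V_t$ and the $L^4_\loc$ bounds in \ref{ii}. Here we take $p=2$ if $d=3$ and $p=8/5$ if $d=2$. By Lemma \ref{lemdens}, for $\xi\in C_c^\infty(\Omega;\R^d)$,
\begin{equation}\label{ell_t}
2\beta\int_{E(t)}\Div(\widetilde\mu\,\xi)\dx=\sigma\int_{\partial^*E(t)}\kappa_{E(t)}\,\xi\cdot\nu_{E(t)}\dH=:\ell(t).
\end{equation}
By \ref{Ncurv}, $\ell(t)$ does not depend on the chosen subsequence.

\textbf{Step 4. Identification of the weak limit in time.}
Fix $\xi$ and $T$, and put
\[
\ell_j(t)=2\beta\int_{E(t)}\Div(\mu_j(t)\xi)\dx .
\]
By \eqref{ell_t}, $\ell_j(t)\to\ell(t)$ along every subsequence on which $\|\mu_j(t)\|_{H^1(\Omega)}$ is bounded. In particular $\ell$ is measurable. Indeed, $\ell(t)=\lim_i\ell_{j_i(t)}(t)$, where $j_i(t)$ is the first index $j\geq i$ with $\|\mu_j(t)\|_{H^1(\Omega)}\leq R(t)+1$.

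For $M>0$, define the set of good times
\[
A_{j,M}=\{t\in(0,T):\ \|\mu_j(t)\|_{H^1(\Omega)}\leq M\}.
\]
Then $(\ell_j-\ell)\chi_{A_{j,M}}\to0$ a.e.\ as $j\to\infty$. The bad times satisfy $|(0,T)\setminus A_{j,M}|\leq C(T)/M^2$ by Step 2. Since $M$ is arbitrary, $\ell_j\to\ell$ in measure on $(0,T)$. On the other hand, $\ell_j$ converges weakly in $L^2(0,T)$ to $t\mapsto2\beta\int_{E(t)}\Div(\mu(t)\xi)\dx$. The two limits must coincide.

Let $\xi$ range over a countable family which is dense for the $C^1$ convergence with supports in a common compact set. We conclude that, for a.e.\ $t$,
\begin{equation}\label{distGT}
2\beta\int_{E(t)}\Div(\mu(t)\xi)\dx=\sigma\int_{\partial^*E(t)}\kappa_{E(t)}\,\xi\cdot\nu_{E(t)}\dH\qquad\text{for all }\xi\in C_c^\infty(\Omega;\R^d).
\end{equation}
Applying Lemma \ref{lemdens} to $\mu(t)$, we obtain $2\beta\mu(t)=\sigma\kappa_{E(t)}$ a.e.\ on $\partial^*E(t)$. This completes the proof of \ref{ii}.
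\end{proof}

We can now prove Theorem \ref{thmCH}. The bounds \eqref{bounds} follow from \eqref{weakCH}, \eqref{enCH}, \eqref{data} and \ref{Am}. Hence Proposition \ref{transfer} gives \ref{i} and \ref{ii}. The functions $m(\vphi_j)$ are uniformly bounded and converge in measure to $m(\vphi)$. Therefore
\[
m(\vphi_j)^s\nabla\mu_j\rightharpoonup m(\vphi)^s\nabla\mu\quad\text{in }L^2(\Omega\times(0,T)),\qquad s\in\{\tfrac12,1\}.
\]
With $s=1$ we pass to the limit in \eqref{weakCH}. With $s=\frac12$, and with the inequality $\sigma P(E(t))\leq\liminf_j\En_{\eps_j}(\vphi_j(t))$ from \cite{Modica}, we pass to the limit in \eqref{enCH}. This proves \ref{iii}. \qed

\section{The Abels--Garcke--Gr\"un system with non-degenerate mobility}\label{secAGG}
We prove Theorem \ref{thmAGG}. Fix $T>0$ and write $\varsigma_j=\rho(\vphi_j)$ and $\varsigma=\rho(\vphi)$ for the densities.

\textbf{Step 1. The phase field.}
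By \eqref{enAGG} and Korn's inequality, $\bv_j$ is bounded in $L^\infty(0,\infty;\mathbf L^2_{\rm div})\cap L^2(0,\infty;\mathbf H^1_{0,\rm div})$. The energies $\En_{\eps_j}(\vphi_j(t))$ and the $L^2$ norms of $\nabla\mu_j$ are bounded as well. Since $|\vphi_j|\leq1$, equation \eqref{weakAGG1} gives the remaining bound in \eqref{bounds}. Proposition \ref{transfer} yields \ref{i} and \ref{ii}. Along a further subsequence, $\bv_j\rightharpoonup\bv$ in $L^2(0,T;\mathbf H^1_{0,\rm div})$, and hence $\varsigma_j\bv_j\rightharpoonup\varsigma\bv$ in $L^2(\Omega\times(0,T))$.

\textbf{Step 2. Strong convergence of the velocity.}
This step is standard; compare \cite{ADG,AL}. Let $\bw\in C_c^\infty(\Omega;\R^d)$ be solenoidal. By \eqref{weakAGG2} and Step 1, the functions $t\mapsto(\varsigma_j\bv_j,\bw)$ are bounded in $H^1(0,T)$. So they converge strongly in $L^2(0,T)$.

The embedding of $\mathbf H^1_{0,\rm div}$ into $\mathbf L^2_{\rm div}$ is compact. Hence, for every $\delta>0$, there is an $L^2$-orthogonal projection $\Pi$ onto the span of finitely many such fields $\bw$ with $\|\bv_j-\Pi\bv_j\|_{L^2(\Omega\times(0,T))}\leq\delta$ for all $j$. The same bound holds for $\bv$. By the previous paragraph, $\int_0^T(\varsigma_j\bv_j,\Pi\bv_j)\dt\to\int_0^T(\varsigma\bv,\Pi\bv)\dt$. Letting $\delta\to0$, we obtain
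\[
\int_0^T(\varsigma_j\bv_j,\bv_j)\dt\to\int_0^T(\varsigma\bv,\bv)\dt .
\]
Expanding the square, we deduce that $\int_0^T\!\int_\Omega\varsigma_j|\bv_j-\bv|^2\dx\dt\to0$. As $\varsigma_j\geq\min\{\rho_1,\rho_2\}$, it follows that $\bv_j\to\bv$ in $L^2(\Omega\times(0,T))$.

\textbf{Step 3. Passage to the limit.}
The coefficients $\vphi_j$, $\rho(\vphi_j)$, $\eta(\vphi_j)$ and $m(\vphi_j)$ are bounded and converge in measure. The velocity converges strongly in $L^2$, while $D\bv_j$ and $\nabla\mu_j$ converge weakly. Hence every term in \eqref{weakAGG1} and \eqref{weakAGG2} passes to the limit. The energy inequality follows, for a.e.\ $t$, by lower semicontinuity as in Section \ref{secCH}. Finally, for solenoidal $\bw\in C_c^\infty(\Omega;\R^d)$,
\[
(\vphi\nabla\mu,\bw)=\int_\Omega\beta(2\chi_{E(t)}-1)\Div(\mu\bw)\dx=2\beta\int_{E(t)}\Div(\mu\bw)\dx .
\]
Thus \eqref{force} follows from \eqref{distGT}. \qed

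\appendix
\section{Some technical results}
\subsection{Limits of diffuse interfaces}
The following statement is contained in the main theorem of Tonegawa \cite{Ton}, after rescaling the wells from $\pm1$ to $\pm\beta$. It is also recalled in \cite{RT}.

\begin{theorem}\label{thmTon}
Let $d\geq2$ and $d/2<p<d$, and assume \ref{AW} and \eqref{ell}--\eqref{ellconv}. Then there is an integral varifold $V$ in $U$ such that, along a subsequence:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item $e_j(u_j)\dx\rightharpoonup\sigma\|V\|$ as Radon measures in $U$, and $\|V\|\geq\Hd\llcorner\partial^*E$;
\item on each connected component of $U\setminus\spt\|V\|$, the sequence $u_j$ converges locally uniformly to $\beta$ or to $-\beta$;
\item $V$ has mean curvature $\bH\in L^q_\loc(\|V\|)$, where $q=\frac{p(d-1)}{d-p}>d-1$;
\item $N\sigma\bH=-2\beta\mu\,\nu_E$ a.e.\ on $\partial^*E$, and $\bH=0$ at $\|V\|$-a.e.\ other point.
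\end{enumerate}
\end{theorem}

\subsection{Integral varifolds with integrable mean curvature}
The next result is a special case of the main theorem of Menne \cite{Menne}.

\begin{theorem}\label{thmMenne}
Let $V$ be an integral varifold in an open subset of $\R^d$, with mean curvature $\bH\in L^1_\loc(\|V\|)$. Then countably many $C^2$ hypersurfaces $M_i$ cover $\|V\|$-almost all of that set, and $\bH=\bH_{M_i}$ holds $\|V\|$-a.e.\ on $M_i$.
\end{theorem}

The density bounds below come from the monotonicity formula \cite[\S17]{Simon}. The upper bound implies the trace inequality of Meyers and Ziemer \cite[Theorem 5.12.4]{Ziemer}, from which the Gauss--Green formula follows by approximation.

\begin{lemma}\label{lemdens}
Let $V$ be an integral varifold in $U$ with $\bH\in L^q_\loc(\|V\|)$, $q>d-1$. For every compact set $G\subset U$ there are $c,C,s_0>0$ such that
\[
cs^{d-1}\leq\|V\|(B_s(y))\leq Cs^{d-1}\qquad\text{for }y\in G\cap\spt\|V\|,\ 0<s<s_0 .
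\]
Suppose in addition that $E$ has finite perimeter and that $\Hd\llcorner\partial^*E\leq\|V\|$. Then every $v\in W^{1,1}_\loc(U)$ is locally $\Hd$-integrable on $\partial^*E$, and
\[
\int_E\Div(v\xi)\dx=\int_{\partial^*E}v\,\xi\cdot\nu_E\dH\qquad\text{for all }\xi\in C_c^1(U;\R^d).
\]
\end{lemma}

\end{document}
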